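# Ising spin correlations on arbitrary isoradial graphs: universality without bounded angles, to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak, Izyurov and Mahfouf proved that the two-point function of the Z-invariant Ising model has a universal critical and massive scaling limit on isoradial graphs with uniformly bounded angles. We remove the angle hypothesis. We also replace convergence by an asymptotic expansion to all orders in the mesh, with constants independent of the graph, the points and the mass. The first lattice-dependent term has order $\delta^2$, and we compute it. The proof rests on an exact form factor series, which we establish on every rhombic tiling of the plane.

## 1. Introduction

### 1.1. The model

A *rhombic tiling* $\Lambda$ of mesh $\delta$ is a locally finite edge-to-edge tiling of $\mathbb C$ by nondegenerate rhombi of side $\delta$. Its vertices split into two colour classes. Each class, with the diagonals joining its vertices, is an isoradial graph, and the two graphs are dual. Let $\Gamma$ be one of them. For an edge $e$ of $\Gamma$, let $\theta_e$ be half the angle of its rhombus at an endpoint of $e$.

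Fix $q\in(-1,1)$. Let $k\in[0,1)$ be the elliptic modulus with nome $|q|$, and put $k'=\sqrt{1-k^2}$ and $K=K(k)$. Baxter's Z-invariant couplings are
$$
\sinh 2J_e=\begin{cases}\operatorname{sc}(2K\theta_e/\pi,k),&q<0\quad\text{(ordered)},\\ \tan\theta_e,&q=0\quad\text{(critical)},\\ k'\operatorname{sc}(2K\theta_e/\pi,k),&q>0\quad\text{(disordered)}.\end{cases}
$$
This is the model of [CIM], written with a real modulus.

Replace $J_e$ by $0$, or by $+\infty$, outside a finite set of edges, and let this set exhaust $\Gamma$. By Griffiths' inequalities, the two-point function converges. These are its *free* and *wired* limits.

### 1.2. Previous results

**Theorem A** ([CIM, Theorem 1.1]). *Suppose that all rhombus angles are bounded below by a fixed positive constant. Let $q=m\delta/2$ with $m\in\mathbb R$ fixed. Then, as $\delta\to0$,*
$$
\delta^{-1/4}\,\mathbb E[\sigma_u\sigma_{u'}]\to \mathcal C_\sigma^2\,\Xi(|u-u'|,m),\qquad \mathcal C_\sigma=2^{1/6}e^{\frac32\zeta'(-1)}.
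$$
*The function $\Xi$ does not depend on the tilings. Moreover $\Xi(\rho,0)=\rho^{-1/4}$, and $\Xi(\rho,m)\sim\rho^{-1/4}$ as $\rho\to0$.*

Here $\Xi$ is the Painlevé III scaling function of [WMTB]. Theorem A gives no rate. Its authors point out that the angle bound is essential to their proof, and suggest that it may be unnecessary, at least at criticality [CIM, §1.3].

Park [P] later treated full-plane multipoint correlations, again with bounded angles. Mahfouf [M2] proved universality on critical doubly periodic graphs, with a normalisation known up to a factor $\delta^{o(1)}$. For degenerating angles there are crossing estimates [M1] and results on the quantum Ising chain [LM], which is a limit of rectangular lattices.

Corrections to scaling are known on the square lattice. See [MW, AP1] at criticality, [WMTB] for the first massive correction, and [FPTW] for the second along the diagonal. Form factor series are also classical there [WMTB, PT, IL].

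For general Z-invariant lattices, the physics literature contains determinant and Pfaffian formulas [B, AP2, R] and work on the scaling limit [AP3]. To my knowledge, it provides neither uniform error bounds nor control of the thermodynamic limit on general tilings.

### 1.3. New results

Let $u\ne u'$ be vertices of $\Gamma$, and put $\rho=|u-u'|$. Let $\alpha_1,\dots,\alpha_N\in(-\pi,\pi)$ be the signed angles that the steps of a shortest path from $u$ to $u'$ in $\Lambda$ make with $u'-u$. For odd $p\geq1$, put
$$
\gamma_p=\frac\delta\rho\sum_{j=1}^Ne^{ip\alpha_j}.
$$
Thus $\gamma_1=1$. We shall see that $\gamma_p$ does not depend on the path, and that $|\gamma_p|\le p$. Finally, set
$$
\Theta(q)=\sum_{n\in\mathbb Z}(-1)^nq^{n^2}=1-2q+O(q^4).
$$

**Theorem 1.** *Let $\Lambda$ be any rhombic tiling.*

*(a) For every $q\in(-1,1)$, the free and wired two-point functions coincide. Denote them by $\mathbb E[\sigma_u\sigma_{u'}]$.*

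*(b) Write $q=m\delta/2$ and $\mu=|m|+1/\rho$. There are universal functions $\Xi_j(\rho,m;\gamma_3,\dots,\gamma_{2j+1})$, polynomial in the $\gamma_p$ and $\bar\gamma_p$, such that for every $M\ge1$, whenever $\delta\mu<1$,*
$$
\Big|\Theta(q)\,\delta^{-1/4}\,\mathbb E[\sigma_u\sigma_{u'}]-\mathcal C_\sigma^2\sum_{j=0}^{M-1}\delta^{2j}\,\Xi_j\Big|\le C_M\,\mu^{1/4}(\delta\mu)^{2M}.\tag{1.1}
$$
*The constant $C_M$ depends only on $M$.*

*(c) We have $\Xi_0=\Xi$. With $\gamma=\operatorname{Re}\gamma_3$ and primes denoting $\partial_\rho$,*
$$
\Xi_1=\frac{m^2}4\Big(\Xi+\big(1+\tfrac\gamma3\big)\rho\,\Xi'\Big)-\frac14\Big(\Xi''+\frac{\Xi'}\rho\Big)-\frac\gamma{12}\Big(\Xi''-\frac{\Xi'}\rho\Big).\tag{1.2}
$$

For example, on every critical isoradial graph,
$$
\mathbb E[\sigma_u\sigma_{u'}]=\mathcal C_\sigma^2\Big(\frac\delta\rho\Big)^{1/4}\Big(1-\frac{1+3\gamma}{64}\,\frac{\delta^2}{\rho^2}+O\Big(\frac{\delta^4}{\rho^4}\Big)\Big)\qquad(\rho>\delta),
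$$
with an absolute implied constant. On the diagonal of the square lattice, $\gamma=1$ and $\rho=2n\delta$. There we recover the classical factor $1-1/(64n^2)$.

**Corollary 2.** *(a) Theorem A holds without any angle hypothesis. For $\delta\mu<1$, its error is at most $C\mu^{1/4}(|m|\delta+\delta^2/\rho^2)$, with $C$ absolute.*

*(b) These rates are optimal. The correction of order $\delta$ is the universal factor $1+m\delta$. At order $\delta^2$, universality fails for every $m$ and $\rho$.*

*(c) On every rhombic tiling, the magnetisation of the plus state at every vertex equals $k^{1/4}$ if $q<0$, and $0$ if $q\ge0$.*

Part (c) is Baxter's formula, proved in [CIM] for bounded angles.

These results follow from an exact formula. For $q\neq0$, put
$$
L=\log(1/|q|),\qquad\lambda=K/\pi,\qquad t(s)=\sqrt{k'}\operatorname{sn}(\lambda s,k').
$$
For a continuous $2L$-periodic function $w$, define
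$$
Z^\pm[w]=\sum_{\substack{n\ge0\\(-1)^n=\pm1}}\frac1{n!}\Big(\frac{t'(0)}\pi\Big)^n\int_{[0,2L]^n}\prod_{j<l}t(s_j-s_l)^2\prod_{j=1}^nw(s_j)\,ds_j .
$$
The series converge absolutely because $|t|\le1$ on $\mathbb R$. For even $N$, write
$$
Z^\pm(\alpha_1,\dots,\alpha_N)=Z^\pm\Big[\prod_{j=1}^Nt(\cdot-i\alpha_j)\Big].
$$

**Theorem 3.** *On every rhombic tiling,*
$$
\mathbb E[\sigma_u\sigma_{u'}]=\begin{cases}\sqrt k\;Z^+(\alpha_1,\dots,\alpha_N),&q<0,\\ \sqrt{k/k'}\;Z^-(\alpha_1,\dots,\alpha_N),&q>0.\end{cases}
$$

**Method.** Without an angle bound, $N$ is not controlled by $\rho/\delta$. Lemma 3.1 overcomes this by estimating discrete exponentials in terms of Euclidean distance alone. A discrete Cauchy formula then reduces the correlation to a finite linear system. We solve that system using a functional equation of Baxter's $TQ$ type.

The exponentials and their contour integrals come from [K, BTR]. Pairing a spinor observable with an explicit kernel is an idea of [CIM]. We use Theorem A only on the square lattice, to identify the leading term and its behaviour as $\rho\to0$.

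Until Section 7, we take $\delta=1$.

## 2. Geometry of rhombic tilings

Versions of the next lemma are well known [K, BT]. We give a proof that needs no angle bound.

**Lemma 2.1.** *The directions of the steps of a shortest path in $\Lambda$ lie in an open half-circle.*

*Proof.* Choose real determinations $\alpha_j$ of the directions with $|\alpha_{j+1}-\alpha_j|<\pi$. Let $z_j$ be the rhombus to the right of step $j$. Let $\beta_j\in(\alpha_j-\pi,\alpha_j)$ be the direction of its other pair of sides.

If $z_j=z_{j+1}$, then $\alpha_{j+1}=\beta_j<\alpha_j$. Going around the other side of $z_j$ gives another shortest path. Its determinations are obtained by exchanging $\alpha_j$ and $\alpha_{j+1}$. Indeed, the two neighbouring turning angles stay in $(-\pi,\pi)$, because no edge enters the interior of $z_j$ and a shortest path cannot backtrack.

Each exchange reduces the number of inversions, so we eventually reach a path with $z_j\ne z_{j+1}$ for all $j$. At the vertex between steps $j$ and $j+1$, these two rhombi occupy the disjoint sectors $(\alpha_j-\pi,\beta_j)$ and $(\beta_{j+1},\alpha_{j+1})$. Hence $\beta_j\le\beta_{j+1}$, and
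$$
\alpha_l>\beta_l\ge\beta_j>\alpha_j-\pi\qquad(j<l).
$$
Two angles differing by at least $\pi$ are never exchanged. So $\alpha_l>\alpha_j-\pi$ for $j<l$ in the original path as well. The mirror argument gives $\alpha_l<\alpha_j+\pi$. ∎

A *track* is a bi-infinite chain of rhombi glued along parallel edges, called its *rungs*. Each edge $c$ is a rung of exactly one track $T(c)$. The midline of a track is strictly monotone in the direction perpendicular to the rungs, and it is proper by local finiteness. It therefore divides the plane into two sides. All rungs directed from one given side to the other have the same direction.

Successive crossings of a track have opposite directions. By Lemma 2.1, a shortest path from $x$ to $y$ thus crosses exactly the tracks separating $x$ from $y$, once each. The multiset $\mathcal D(x,y)$ of its directions is consequently independent of the path.

**Lemma 2.2.** *For every edge $c$ and rhombus $z$, there is an angle $\varphi$ with the following property. For all vertices $x\in c$ and $y\in z$, every direction in $\mathcal D(x,y)$ is within $\pi/2$ of $\varphi$, and strictly so unless it comes from $T(c)$.*

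We call such an angle *adapted* to $(c,z)$.

*Proof.* Suppose first that $z$ is not on $T(c)$. Choose $x\in c$ separated from $z$ by $T(c)$. Choose $y\in z$ separated from $c$ by both tracks through $z$. Then $\mathcal D(x,y)$ contains all the directions in question, and Lemma 2.1 applies.

If $z$ is on $T(c)$, let $\varphi$ be the normal to $c$ in which the track advances towards $z$. Any $x\in c$ and $y\in z$ are joined by a path made of steps along the border of the track and at most one rung. The border steps are strictly within $\pi/2$ of $\varphi$. This path must cross every separating track from the side of $x$ to the side of $y$. ∎

## 3. An estimate independent of the angles

From now on $0<q<1$. Black vertices carry the model with parameter $-q$, and white vertices carry the model with parameter $q$. These models are Kramers–Wannier dual, since $k'\operatorname{sc}(v,k)\operatorname{sc}(K-v,k)=1$.

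Put
$$
\psi_+(s)=\operatorname{dn}(\lambda s,k'),\qquad\psi_-(s)=\sqrt{k'}\operatorname{cn}(\lambda s,k').
$$
The standard period relations read
$$
\begin{gathered}
t(s+2L)=-t(s),\qquad t(s+i\pi)=1/t(s),\\
\psi_\pm(s+2L)=\pm\psi_\pm(s),\qquad\psi_\pm(s+i\pi)=-i\,\frac{\psi_\mp(s)}{t(s)},\qquad\psi_\pm(s+2\pi i)=-\psi_\pm(s).
\end{gathered}\tag{3.1}
$$
All three functions have simple poles exactly at $i\pi+2L\mathbb Z+2\pi i\mathbb Z$. The zeros of $t$ are simple and form the lattice $2L\mathbb Z+2\pi i\mathbb Z$. The zeros of $\psi_\pm$ have real parts in $L+2L\mathbb Z$. Also, $t'(0)=\lambda\psi_+(0)\psi_-(0)$.

With $g(\omega)=(1-\omega)/(1+\omega)$, we have
$$
t(L+s)=\prod_{n=1,3,5,\dots}g(q^ne^s)\,g(q^ne^{-s}).\tag{3.2}
$$
Indeed, both sides have the same zeros and poles, satisfy the first line of (3.1), and are positive at $s=0$. In particular, $|t(s)|\le1$ for $|\operatorname{Im}s|\le\pi/2$.

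**Lemma 3.1.** *Let $\alpha_1,\dots,\alpha_N\in[-\pi/2,\pi/2]$ and $R=|\sum_je^{i\alpha_j}|$.*

*(a) For odd $p\ge1$, we have $|\sum_je^{ip\alpha_j}|\le pR$.*

*(b) Suppose that $\pi/6\le|h|\le\pi/4$ and $h\sum_j\sin\alpha_j\ge0$. Then*
$$
\Big|\prod_jt(L+x+ih-i\alpha_j)\Big|\le\exp\big(-\tfrac23qR\cosh x\big)\qquad(-L\le x\le L).
$$

*Proof.* (a) Since $|e^{2i\alpha}+1|=2\cos\alpha$ for $|\alpha|\le\pi/2$,
$$
|e^{ip\alpha}-(-1)^{(p-1)/2}e^{i\alpha}|\le(p-1)\cos\alpha.
$$
Sum over $j$ and use $\sum_j\cos\alpha_j\le R$.

(b) By symmetry, assume $h>0$. For $0<a\le1$, put $\kappa=2a/(1+a^2)\in[a,1]$ and $B(y)=\operatorname{artanh}(\kappa y)$. Then $-\log|g(ae^{i\theta})|=B(\cos\theta)$, where the value $+\infty$ is allowed. Since $B'\ge\kappa$,
$$
B(\cos(\alpha-h))\ge B(\sin h\sin\alpha)+\kappa\cos h\cos\alpha .
$$
For $|v|\le1$ and odd $p$, we have $|v^p-v|\le\frac{p-1}2(1-v^2)$. The power series of $B$ therefore gives
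$$
|B(\sin h\sin\alpha)-B(\sin h)\sin\alpha|\le\frac{\kappa\sin^3h}{2\cos^2h}\cos^2\alpha\le\frac\kappa2\cos h\cos\alpha .
$$
Now $\frac12\cos h\ge\frac13$ and $B(\sin h)\ge\kappa/2$. Summing over $j$, we obtain
$$
\sum_jB(\cos(\alpha_j-h))\ge\frac\kappa3\sum_j\cos\alpha_j+\frac\kappa2\sum_j\sin\alpha_j\ge\frac{aR}3 .
$$
Apply this to (3.2) with $a=q^ne^{\pm x}$. All contributions are nonnegative, and those with $n=1$ give the claim. ∎

## 4. The Cauchy kernel

Direct each edge of $\Lambda$ from white to black. A *lift* of an edge is a real determination $\theta$ of its direction. A *spinor* is a function of lifted edges that changes sign under $\theta\mapsto\theta+2\pi$. Lifts of two consecutive sides of a rhombus are *adjacent* if they differ by less than $\pi$. When no lift is specified, we use one fixed in advance.

Consider a rhombus with black vertices $v_0,v_1$, white vertices $u_0,u_1$ and sides $c_{ab}=(v_au_b)$. Define $\hat\theta\in(0,\pi/2)$ by $\tan\hat\theta=\sinh2J_{v_0v_1}$. The *propagation equation* is
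$$
X(c_{00})=X(c_{01})\cos\hat\theta+X(c_{10})\sin\hat\theta.\tag{4.1}
$$
It is required for every such labelling, with the lifts of $c_{01}$ and $c_{10}$ adjacent to that of $c_{00}$. The values on one pair of opposite sides are thus an orthogonal transform of the values on the other pair. Hence any two solutions satisfy
$$
(XY)(c_{00})+(XY)(c_{11})=(XY)(c_{01})+(XY)(c_{10}).\tag{4.2}
$$

Define the discrete exponentials $\mathbf e_x(s)$ by setting $\mathbf e_x=1$ at a base vertex and
$$
\mathbf e_y(s)=\mathbf e_x(s)\,t(s-i\alpha)\quad\text{for neighbours }x\text{ and }y=x+e^{i\alpha}.
$$
This is consistent because $t(s+i\pi)t(s)=1$.

Write $\psi_x=\psi_+$ for white $x$ and $\psi_x=\psi_-$ for black $x$. Set $f_{x,\alpha}(s)=\mathbf e_x(s)\psi_x(s-i\alpha)$. For $x,y$ as above, (3.1) gives
$$
f_{y,\alpha\pm\pi}=\pm if_{x,\alpha},\qquad f_{x,\alpha}(s+i\pi)=-i\,\frac{\psi_y(s-i\alpha)}{\mathbf e_y(s)}.\tag{4.3}
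$$
For an edge $c$ with white endpoint $x$ and lift $\theta$, put $f_c=f_{x,\theta}$.

The spinor $c\mapsto f_c(s)$ solves (4.1), as in [BTR]. To check this, let $2\beta$ be the angle at $u_0$. Let the lifts of $c_{00},c_{01},c_{10}$ be $\theta,\ \theta+2\beta-\pi,\ \theta+2\beta$. Put $a=\lambda(s-i\theta)$ and $b=2i\lambda\beta$, and use the modulus $k'$. After division by $\mathbf e_{u_0}$, the three values are
$$
\operatorname{dn}a,\qquad-ik'\operatorname{sn}a\operatorname{cn}(a-b),\qquad\operatorname{dn}(a-b).
$$
Jacobi's imaginary transformation gives $\sin\hat\theta=1/\operatorname{dn}b$ and $i\cos\hat\theta=k'\operatorname{sn}b/\operatorname{dn}b$. So (4.1) is the addition formula
$$
\operatorname{dn}(a-b)=\operatorname{dn}a\operatorname{dn}b+k'^2\operatorname{sn}a\operatorname{sn}b\operatorname{cn}(a-b).
$$
For the opposite orientation, replace $b$ by $-b$.

Write $\int_{(h)}$ for the integral over one period $2L$ of the line $\operatorname{Im}s=h$. For an edge $c$, a rhombus $z$ and a side $c'$ of $z$, define
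$$
G_z(c,c')=\frac\lambda\pi\int_{(\varphi)}f_c(s+i\pi)f_{c'}(s)\,ds,\qquad\varphi\text{ adapted to }(c,z).
$$
The integrand has periods $2L$ and $2\pi i$, and does not depend on the base vertex.

**Lemma 4.1.** *The kernel is well defined, and $G_z(c,\cdot)$ solves (4.1) in $z$. Moreover:*

*(a) If $c'\ne c$, then $G_z(c,c')=G(c,c')$ does not depend on $z$. One may replace $\varphi$ by the rung direction, pointing away from $c$, of any track other than $T(c)$ that separates $c$ from an endpoint of $c'$.*

*(b) The values $G_z(c,c)$ for the two rhombi containing $c$ are $1$ and $-1$.*

*(c) Let the sides $c',c''$ of $z$ meet at $y$ and have adjacent lifts. Let $\ell$ be the length of the diagonal of $z$ not containing $y$. Then, for each endpoint $x$ of $c$,*
$$
|G_z(c,c')-G_z(c,c'')|\le C(q)\,\ell\,e^{-\frac23q|y-x|}.
$$

*Proof.* Write $c=(x'x)$ and $c'=(yy')$, with $x,y$ at minimal graph distance. By (4.3), the integrand is a unimodular constant times
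$$
\psi_x(s-i\alpha)\,\frac{\mathbf e_y(s)}{\mathbf e_x(s)}\,\psi_y(s-i\alpha'),\qquad e^{i\alpha}=x-x',\quad e^{i\alpha'}=y'-y .
$$
Since $\Lambda$ is bipartite, $\alpha\in\mathcal D(x',y)$ and $\alpha'\in\mathcal D(x,y')$. So every pole has height congruent to $\pi$ plus one of the directions in Lemma 2.2. In particular, the strip $|\operatorname{Im}s-\varphi|<\pi/2$ contains no pole. The same contour serves all four sides of $z$, so (4.1) holds.

(a) Such a track exists. Indeed, take an endpoint of $c'$ outside $c$. Some track separates it from the endpoint of $c$ on the same side of $T(c)$. The direction of any such track lies, modulo $2\pi$, in the pole-free strip of every adapted $\varphi$, for both choices of $z$.

(b) Here $\varphi$ is the normal to $c$ pointing into $z$, and the integrand is $-\frac i\lambda(t'/t)(s-i\theta)$. The two integrals $\int_{(\pm\pi/2)}t'/t$ are opposite because $t'/t$ is odd. They differ by $2\pi i$ by the residue theorem.

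(c) The difference of the integrands has modulus
$$
|\psi_x(s-i\alpha)|\,\Big|\frac{\mathbf e_y(s)}{\mathbf e_x(s)}\Big|\,|\psi_y(s-i\alpha')-\psi_y(s-i\alpha'')|,
$$
where $|\alpha'-\alpha''|\le\pi\ell/2$ is the angle of $z$ at $y$. Move the contour to height $\varphi+h$, with $h$ as in Lemma 3.1(b) for the directions $\mathcal D(x,y)-\varphi$. The admissible values of $h$ fill an interval of length $\pi/12$. We can therefore keep the contour at distance at least $1/100$ from the poles of the three $\psi$ functions. The three factors are then bounded by $C(q)$, $e^{-\frac23q|y-x|}$ and $C(q)\ell$. ∎

## 5. A finite linear system

### 5.1. The order–disorder observable

Let $V$ be a finite set of vertices of one colour. Put the free model on $V$. On the other colour put its dual, in which $J=\infty$ on every edge not dual to an edge inside $V$. Denote both expectations by $\langle\cdot\rangle_V$.

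Let $a,b$ be vertices of opposite colours, joined by a simple path $\Pi$ all of whose edges have an endpoint in $V$. We use the Kadanoff–Ceva fermionic observable with insertions at $a$ and $b$; see [KC], [CCK] and [CIM, §§2.1–2.2]. It is a real spinor $X_z(c)$, defined for edges $c$ with an endpoint in $V$ and rhombi $z$ containing $c$. It has these standard properties.

- **(K1)** The values at $c$ from its two rhombi agree if $c\notin\Pi$, and are opposite if $c\in\Pi$.
- **(K2)** Equation (4.1) holds in every rhombus with two vertices in $V$. In a rhombus with exactly one vertex $y\in V$, the two sides at $y$ have equal values at adjacent lifts.
- **(K3)** $|X|\le1$.
- **(K4)** If $c=(ay)$, then $|X(c)|=\langle\sigma_y\sigma_b\rangle_V$.

In the references, the observable lives on a double cover that differs from ours by branching at $a$ and $b$. Cutting along $\Pi$ gives (K1). We apply the construction to a large finite piece of the tiling, with zero couplings on edges of the colour of $V$ that are not inside $V$. The second part of (K2) is then (4.1) with $\hat\theta=0$ or $\pi/2$.

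For (K3), recall that $X(c)$ is the high-temperature expansion of a two-point function on $V$, with signs inserted in the numerator. In (K4), the two insertions at $a$ cancel.

### 5.2. The system

Let $x_0,\dots,x_N$ be a shortest path, with $N\geq2$ even, and let $c_j=(x_{j-1}x_j)$. In Sections 5 and 6, we rotate the plane so that its directions $\alpha_j$ lie in $(-\pi/2,\pi/2)$.

Normalise $\mathbf e_{x_1}=1$, and put $f_j=f_{x_{j-1},\alpha_j}$. By (4.3), $f_j=\eta_jf_{c_j}$ with $|\eta_j|=1$. Define
$$
A_{jl}=\frac\lambda{2\pi}\Big(\int_{(\pi/2)}+\int_{(-\pi/2)}\Big)f_j(s+i\pi)f_l(s)\,ds,\qquad1\le j,l\le N .
$$
The shift $s\mapsto s+i\pi$ exchanges $j$ and $l$ and reverses the sign of the integrand. Thus $A$ is antisymmetric. For $j<l$, the integrand is holomorphic on $|\operatorname{Im}s|\le\pi/2$, and
$$
A_{jl}=-\frac{i\lambda}\pi\int_{-L}^L\psi_{x_j}(s-i\alpha_j)\Big[\prod_{j<n<l}t(s-i\alpha_n)\Big]\psi_{x_{l-1}}(s-i\alpha_l)\,ds.\tag{5.1}
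$$
Apply Lemma 4.1(a) at height $\alpha_l$ if $j<l$, and at height $\alpha_l+\pi$ if $j>l$. This gives $A_{jl}=\eta_j\eta_lG(c_j,c_l)$ for $j\ne l$.

Let $\langle\cdot\rangle$ denote either the free or the wired limit on the colour of $x_0$.

**Proposition 5.1.** *We have $|\det A|=\langle\sigma_{x_0}\sigma_{x_N}\rangle^2$. Moreover, every solution $(\xi_2,\dots,\xi_N)$ of*
$$
\sum_{l=2}^NA_{jl}\xi_l=0\qquad(2\le j\le N)\tag{5.2}
$$
*satisfies*
$$
\langle\sigma_{x_2}\sigma_{x_N}\rangle\,\Big|\sum_{l=2}^NA_{1l}\xi_l\Big|=\langle\sigma_{x_0}\sigma_{x_N}\rangle\,|\xi_2|.\tag{5.3}
$$

*Proof.* **Choice of $V$.** For the free limit, take $V$ of the colour of $x_0$. For the wired limit, take the other colour. Let $V$ consist of all vertices of that colour in a disc centred at the origin.

An edge $e$ of that colour has exactly one endpoint in the disc for a set of radii of measure at most $|e|$. Also, $|e||e^*|$ is twice the area of its rhombus, where $e^*$ is the dual edge. Averaging over radii in $[n,2n]$, we find one for which
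$$
\sum_{e\text{ leaving }V}|e^*|\le Cn.\tag{5.4}
$$

**Cauchy formula.** Take $X$ with $a=x_1$, $b=x_N$ and $\Pi=(c_2,\dots,c_N)$. For fixed $j$, consider
$$
\Sigma_j=\sum_c\big[X_{\rm left}(c)\,G_{\rm left}(c_j,c)-X_{\rm right}(c)\,G_{\rm right}(c_j,c)\big].
$$
The sum runs over edges with an endpoint in $V$. The subscripts denote the rhombi on the two sides of $c$.

First group the terms by rhombi. A rhombus with two vertices in $V$ contributes zero, by (4.2). For the other rhombi, use (K2), (K3), Lemma 4.1(c) and (5.4). We obtain $\Sigma_j=O(ne^{-2qn/3})$ as $n\to\infty$.

Now group the terms by edges. An edge contributes only if exactly one of $X$ and $G$ changes sign across it. Hence
$$
\tfrac12\Sigma_j=\sum_{l\ge2,\ l\ne j}G(c_j,c_l)X_{\rm left}(c_l)\pm\mathbf 1_{j=1}X(c_1).
$$
By (K3), we can pass to a subsequence along which each $X_{\rm left}(c_l)/\eta_l$ converges to some $\xi_l$. The limit solves (5.2). By (K4),
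$$
|\xi_2|=\langle\sigma_{x_2}\sigma_{x_N}\rangle,\qquad\Big|\sum_{l\ge2}A_{1l}\xi_l\Big|=\langle\sigma_{x_0}\sigma_{x_N}\rangle .
$$
Both numbers are positive by Griffiths' inequalities.

**Linear algebra.** Let $A'=(A_{jl})_{j,l\ge3}$, which is the matrix of the path $x_2,\dots,x_N$. Replace the second basis vector by $(0,\xi_2,\dots,\xi_N)/\xi_2$. After this congruence of determinant one, the second row and column vanish except in positions $(1,2)$ and $(2,1)$. Therefore
$$
\det A=\Big(\xi_2^{-1}\sum_{l\ge2}A_{1l}\xi_l\Big)^2\det A'.
$$
The determinant formula follows by induction on $N$, starting from the empty matrix. In particular, $A'$ is invertible. So every solution of (5.2) is a multiple of the one just constructed, and (5.3) follows. ∎

### 5.3. Proof of Theorem 1(a)

The matrix $A$ does not depend on the boundary conditions. This proves the claim away from criticality.

The Jacobi amplitude is concave on $[0,K]$, so $\operatorname{sc}(2K\theta/\pi,k)\ge\tan\theta$. By duality, $k'\operatorname{sc}(2K\theta/\pi,k)\le\tan\theta$. Hence, on a fixed graph, the two-point functions satisfy
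$$
\mathbb E_{q}\le\mathbb E_0^{\rm free}\le\mathbb E_0^{\rm wired}\le\mathbb E_{-q}.
$$
The two outer terms equal $|\det A|^{1/2}$ for the two colourings of the path.

As $q\to0$, we have $\lambda\to\frac12$, $t(s)\to\tanh(s/2)$ and $\psi_\pm(s)\to1/\cosh(s/2)$. For $q\le\frac12$, formula (3.2) gives
$$
|1-t(s)^2|\le Ce^{-|\operatorname{Re}s|}\qquad(|\operatorname{Re}s|\le L,\ |\operatorname{Im}s|\le\pi/2).
$$
The same bound holds for $|\psi_\pm|^2$, because $\psi_+^2=1-k't^2$, $\psi_-^2=k'-t^2$ and $k'=t(L)^2$. By dominated convergence in (5.1), the two matrices have the same limit. Thus
$$
\mathbb E_0^{\rm free}=\mathbb E_0^{\rm wired}=\lim_{q\to0}\mathbb E_{\pm q}.\tag{5.5}
$$
This completes the proof. ∎

## 6. Proof of Theorem 3

We construct a solution of (5.2) from the series $Z^\pm$.

We repeatedly move all contours in $Z^\pm[w]$ simultaneously from $\mathbb R$ to $\mathbb R+ih$. This is allowed when $w$ has no pole in between. Indeed, each integral is holomorphic in a common shift of its variables, and is invariant under real shifts.

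**Step 1: a functional equation.** For $\varepsilon=\pm$, put
$$
W(s)=\prod_{j=2}^Nt(s-i\alpha_j),\qquad Q^\varepsilon(a)=Z^\varepsilon[\,W\,t(\cdot-a)\,].
$$
The function $W$ is holomorphic for $|\operatorname{Im}s|<h_0$, where $h_0=\pi-\max_j|\alpha_j|>\pi/2$. Contours at a height $h\in(-h_0,h_0)$ define $Q^\varepsilon(a)$ for $|\operatorname{Im}a-h|<\pi$. So $Q^\varepsilon$ continues holomorphically to $|\operatorname{Im}a|<\pi+h_0$. It satisfies $Q^\varepsilon(a+2L)=\varepsilon Q^\varepsilon(a)$.

We claim that
$$
Q^\varepsilon(s-i\pi)-Q^\varepsilon(s+i\pi)=2i\,W(s)\,Q^{-\varepsilon}(s).\tag{6.1}
$$
Take $s$ real and $\eta>0$ small. The two terms on the left have the same weight $W/t(\cdot-s)$, integrated at heights $-\eta$ and $\eta$ respectively.

In the $n$-fold integral, move the contours from $-\eta$ to $\eta$ one at a time. Each move crosses one simple pole, at $s_j=s$. It contributes the factor
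$$
2\pi i\cdot\frac{t'(0)}\pi\cdot\frac{W(s)}{t'(0)}=2iW(s).
$$
In this residue, the interaction $t(s_l-s)^2$ changes the weight of each remaining variable to $W\,t(\cdot-s)$. This weight has no pole near $\mathbb R$, so the remaining contours can be returned to $\mathbb R$. There are $n$ equal contributions, which turn $1/n!$ into $1/(n-1)!$. This proves (6.1).

Equation (6.1) continues $Q^\pm$ meromorphically to $\mathbb C$.

**Step 2: an elliptic function.** Set $F^\varepsilon(s)=\frac12\big(Q^\varepsilon(s+i\pi)+Q^\varepsilon(s-i\pi)\big)$. By (6.1),
$$
F^\varepsilon(s)=Q^\varepsilon(s\pm i\pi)\pm iW(s)Q^{-\varepsilon}(s).\tag{6.2}
$$
Since $W(s+i\pi)=1/W(s)$, it follows that
$$
F^\varepsilon(s+i\pi)=Q^\varepsilon(s)-i\,\frac{Q^{-\varepsilon}(s+i\pi)}{W(s)}=-i\,\frac{F^{-\varepsilon}(s)}{W(s)}.\tag{6.3}
$$
Thus $F^\varepsilon(s+2\pi i)=-F^\varepsilon(s)$ and $F^\varepsilon(s+2L)=\varepsilon F^\varepsilon(s)$. Both $F^\pm$ are holomorphic for $|\operatorname{Im}s|<h_0$. By (6.3), their poles are therefore among those of $W$, counted with multiplicity.

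Now take $\varepsilon=+$ if $x_0$ is black and $\varepsilon=-$ if $x_0$ is white, so that $\psi_{x_1}=\psi_\varepsilon$. For $l\ge2$, the function
$$
f_l(s)=\psi_{x_{l-1}}(s-i\alpha_l)\prod_{2\le j<l}t(s-i\alpha_j)
$$
has the same multipliers as $F^\varepsilon$. Its poles, with multiplicity, are exactly those of $\prod_{j=2}^lt(s-i\alpha_j)$.

Subtract suitable multiples of $f_N,f_{N-1},\dots,f_2$ from $F^\varepsilon$, in this order, to remove all its poles. The remainder is entire, bounded and antiperiodic, so it is zero. Hence
$$
F^\varepsilon=\sum_{l=2}^N\xi_lf_l .
$$
Evaluate this at $s=i\alpha_2$, where $W$ and $f_3,\dots,f_N$ vanish. By (6.2),
$$
\xi_2\,\psi_\varepsilon(0)=Q^\varepsilon(i\alpha_2+i\pi)=Z^\varepsilon(\alpha_3,\dots,\alpha_N).\tag{6.4}
$$

**Step 3: the coefficients solve (5.2).** For $j\ge2$, we must show that
$$
\Big(\int_{(\pi/2)}+\int_{(-\pi/2)}\Big)f_j(s+i\pi)F^\varepsilon(s)\,ds=0 .
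$$
Use (6.2) with the lower sign on the upper line, and with the upper sign on the lower line.

By (4.3), $f_j(s+i\pi)W(s)$ is holomorphic on $|\operatorname{Im}s|\le\pi/2$. So the two terms containing $WQ^{-\varepsilon}$ cancel. After a shift of the variable, the other two terms are
$$
\Big(\int_{(\pi/2)}-\int_{(-\pi/2)}\Big)f_j(s)Q^\varepsilon(s)\,ds.
$$
This also vanishes, by Cauchy's theorem.

**Step 4: the first row.** By (5.1), the definition of $F^\varepsilon$ and (3.1),
$$
\begin{aligned}
\sum_{l\ge2}A_{1l}\xi_l&=-\frac{i\lambda}\pi\int_{(0)}\psi_\varepsilon(s-i\alpha_1)F^\varepsilon(s)\,ds\\
&=-\frac{i\lambda}{2\pi}\Big(\int_{(-\pi)}-\int_{(\pi)}\Big)\psi_\varepsilon(s-i\alpha_1+i\pi)\,Q^\varepsilon(s)\,ds .
\end{aligned}
$$
Modulo $2L$, the only pole between these lines is at $s=i\alpha_1$. The residue of the $\psi_\varepsilon$ factor there is $-i\psi_{-\varepsilon}(0)/t'(0)=-i/(\lambda\psi_\varepsilon(0))$. Therefore
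$$
\psi_\varepsilon(0)\sum_{l\ge2}A_{1l}\xi_l=-i\,Z^\varepsilon(\alpha_1,\dots,\alpha_N).\tag{6.5}
$$
Insert (6.4) and (6.5) into (5.3). Induction on $N$ gives
$$
|Z^\varepsilon(\alpha_1,\dots,\alpha_N)|=Z^\varepsilon[1]\,\langle\sigma_{x_0}\sigma_{x_N}\rangle.\tag{6.6}
$$

**Step 5: the sign.** The substitution $s_j\mapsto-s_j$ shows that $Z^\varepsilon(\alpha_1,\dots,\alpha_N)$ is real.

Every sequence in $(-\pi/2,\pi/2)^N$ occurs as a shortest path in some tiling. To build one, extend the path by horizontal steps in both directions, translate it by $i\mathbb Z$, and join the copies by vertical edges. So, by (6.6), the continuous function $Z^\varepsilon$ never vanishes on this cube. It is positive at the origin, and hence everywhere on the cube.

**Step 6: the normalisation.** Take all $\alpha_j=0$ in the ordered isotropic square lattice, and let $N\to\infty$. The weight is at most $k'^{N/2}$, so $Z^+(0,\dots,0)\to1$. By the Onsager–Yang formula [MW], the correlation tends to $(1-k'^2)^{1/4}=\sqrt k$. Hence $Z^+[1]=k^{-1/2}$.

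For $N=2$, Step 2 gives $F^\varepsilon(s)=Z^\varepsilon[1]\,\psi_\varepsilon(s-i\alpha_2)/\psi_\varepsilon(0)$ for both signs. Comparing (6.3) with (3.1), we obtain $Z^-[1]=\sqrt{k'}\,Z^+[1]$.

Finally, $\arg(x_N-x_0)\in(-\pi/2,\pi/2)$. Measuring the angles from this direction amounts to a contour shift that crosses no pole. This proves Theorem 3. ∎

## 7. The asymptotic expansion

We restore the mesh $\delta$. Suppose first that $m\ne0$, and put
$$
q=|m|\delta/2,\qquad R=\rho/\delta,\qquad r=4qR=2|m|\rho,\qquad\varepsilon=-\operatorname{sign}m .
$$
Angles are again measured from $u'-u$. Define
$$
d\nu_n=\frac1{n!}\prod_{j<l}\tanh^2\frac{s_j-s_l}2\prod_{j=1}^n\frac{ds_j}{2\pi},\qquad P_p=\sum_{j=1}^ne^{ps_j},
$$
and
$$
[\![U]\!]=\sum_{(-1)^n=\varepsilon}\int_{\mathbb R^n}U\,e^{-r\sum_j\cosh s_j}\,d\nu_n,\qquad\tau(r)=[\![1]\!].
$$

**Proposition 7.1.** *There are polynomials $z_j$ of degree at most $j$ in $\gamma_p,\bar\gamma_p$ ($3\le p\le2j+1$), with coefficients depending only on $r$ and $\varepsilon$, such that*
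$$
\Big|Z^\varepsilon(\alpha_1,\dots,\alpha_N)-\sum_{j<M}q^{2j}z_j\Big|\le C_MR^{-2M}\tau(r/7).
$$
*They satisfy $|z_j|\le C_jr^{-2j}\tau(r/7)$ on the polydisc $|\gamma_p|\le p$. Moreover, $z_0=\tau$ and*
$$
z_1=\big(1+\tfrac\gamma3\big)r\tau'-4\Big(\tau''+\frac{\tau'}r\Big)-\frac{4\gamma}3\Big(\tau''-\frac{\tau'}r\Big).\tag{7.1}
$$

*Proof.* **The integrand.** By Lemma 2.1, all $\alpha_j$ lie strictly within $\pi/2$ of some angle $\varphi$, and necessarily $|\varphi|<\pi/2$. Apply Lemma 3.1 to the angles $\alpha_j-\varphi$. Part (a) gives $|\gamma_p|\le p$. Part (b) applies on the line of height $h=\varphi+\pi/4$ if $\varphi\le0$, and $h=\varphi-\pi/4$ otherwise. In both cases $|h|\le\pi/4$.

Move the contours to this height, which crosses no pole, and replace each $s_j$ by $L+s_j$. By (3.2),
$$
t(s)=\tanh\frac s2\prod_{a\ge1}g(q^{2a}e^s)g(q^{2a}e^{-s}),\qquad2t'(0)=\prod_{a\ge1}g(q^{2a})^2.
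$$
Thus $Z^\varepsilon=\sum_{(-1)^n=\varepsilon}\int_{(\mathbb R+ih)^n}I\,d\nu_n$, where
$$
I=\prod_{j=1}^n\prod_{l=1}^Nt(L+s_j-i\alpha_l)\cdot\prod_{j,l=1}^n\prod_{a\ge1}g(q^{2a}e^{s_j-s_l})^2
$$
if all $|\operatorname{Re}s_j|<L$, and $I=0$ otherwise.

The term $n=0$ contributes no error. For $n\ge1$, put $H=\sum_j\cosh(\operatorname{Re}s_j)\ge1$. The second factor of $I$ lies in $[0,1]$, so Lemma 3.1(b) gives
$$
|I|\le e^{-rH/6}.\tag{7.2}
$$
Now use $\log g(\omega)=-2\sum_{p\text{ odd}}\omega^p/p$. When all $|\operatorname{Re}s_j|<L$, we get $I=e^{-\Phi(q)}$, where
$$
\Phi(\omega)=\sum_{p=1,3,5,\dots}\frac{\frac r2\,\omega^{p-1}(\bar\gamma_pP_p+\gamma_pP_{-p})+4\omega^{2p}P_pP_{-p}}{p\,(1-\omega^{2p})}.
$$
Here $r$, the $\gamma_p$ and the $s_j$ are held fixed as $\omega$ varies. Note that $\Phi(0)=r\sum_j\cosh s_j$, so $|e^{-\Phi(0)}|\le e^{-rH/6}$ as well.

**Taylor expansion.** We have $|P_{\pm p}|\le(2H)^p$ and $|\gamma_p|\le p$. Hence $\Delta=\Phi-\Phi(0)$ is even, holomorphic and bounded by $C(1+rH)$ on the disc $|\omega|\le1/(4H)$. Write
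$$
e^{-\Delta(\omega)}=\sum_{j\ge0}U_j\omega^{2j},\qquad E_M(\omega)=\sum_{l<M}\frac{(-\Delta(\omega))^l}{l!}.
$$
These two functions have the same Taylor coefficients below order $2M$. Cauchy's estimate for $E_{j+1}$ therefore gives
$$
|U_j|\le C_jH^{2j}(1+rH)^j.\tag{7.3}
$$
We claim that
$$
\Big|I-e^{-\Phi(0)}\sum_{j<M}U_jq^{2j}\Big|\le C_M(qH)^{2M}(1+rH)^Me^{-rH/6}.\tag{7.4}
$$
If $qH>1/8$, this follows directly from (7.2) and (7.3).

If $qH\le1/8$, then all $|\operatorname{Re}s_j|<L$. Cauchy's estimates give
$$
|\Delta(q)|\le C(qH)^2(1+rH),\qquad\Big|E_M(q)-\sum_{j<M}U_jq^{2j}\Big|\le C_M(qH)^{2M}(1+rH)^M .
$$
Taylor's formula for the exponential gives
$$
|e^{-\Phi(q)}-e^{-\Phi(0)}E_M(q)|\le|\Delta(q)|^M\max\big(|e^{-\Phi(q)}|,|e^{-\Phi(0)}|\big).
$$
Together with (7.2), these bounds prove (7.4).

Since $qH=rH/(4R)$, the right side of (7.4) is at most $C_MR^{-2M}e^{-rH/7}$. Integrate and sum over $n$. In the main terms, shift the contours back to $\mathbb R$. This proves the expansion with $z_j=[\![U_j]\!]$. The bound on $z_j$ follows from (7.3). Its polynomial form is read off from $\Phi$.

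**The first coefficient.** Expand $\Phi$ to order $\omega^2$, and use the symmetry $s_j\mapsto-s_j$. We find
$$
z_1=-r[\![P_1]\!]-4[\![P_1P_{-1}]\!]-\tfrac{r\gamma}3[\![P_3]\!].\tag{7.5}
$$
Replace the exponential weight in $\tau$ by $e^{-(aP_1+bP_{-1})/2}$, with $a,b>0$. By translation invariance of $\nu_n$, the result is $\tau(\sqrt{ab})$. Differentiating at $a=b=r$ gives
$$
[\![P_1]\!]=-\tau',\qquad[\![P_1^2]\!]=\tau''-\tau'/r,\qquad[\![P_1P_{-1}]\!]=\tau''+\tau'/r .
$$
Next, integrate by parts with the vector field $\sum_je^{2s_j}\partial_{s_j}$. We have
$$
\frac d{ds}\log\tanh^2\frac s2=\frac2{\sinh s},\qquad\frac{e^{2a}-e^{2b}}{\sinh(a-b)}=2e^{a+b}.
$$
These identities give $[\![\,2P_1^2-\frac r2(P_3-P_1)\,]\!]=0$. Substituting into (7.5) proves (7.1). ∎

### Proof of Theorem 1(b) and (c)

Recall the theta constant identities $\sqrt k=\vartheta_2/\vartheta_3$ and $\sqrt{k/k'}=\vartheta_2/\vartheta_4$. Here $\vartheta_3=\Theta(-q)$, $\vartheta_4=\Theta(q)$ and $\vartheta_2=2q^{1/4}\sum_{n\ge0}q^{n(n+1)}$. For both signs of $m$, Theorem 3 thus becomes
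$$
\Theta(m\delta/2)\,\delta^{-1/4}\,\mathbb E[\sigma_u\sigma_{u'}]=(8|m|)^{1/4}\Big(\sum_{n\ge0}q^{n(n+1)}\Big)Z^\varepsilon(\alpha_1,\dots,\alpha_N).\tag{7.6}
$$
Let $\delta\to0$ on the square lattice. Proposition 7.1 and Theorem A give
$$
\mathcal C_\sigma^2\,\Xi(\rho,m)=(8|m|)^{1/4}\tau(2|m|\rho),\qquad\tau(r)\sim2^{-1/2}\mathcal C_\sigma^2\,r^{-1/4}\quad(r\to0).\tag{7.7}
$$
Since $\tau$ is decreasing, it follows that
$$
|m|^{1/4}\tau(r/7)\le C|m|^{1/4}(1+r^{-1/4})\le C\mu^{1/4}.\tag{7.8}
$$
For $m\ne0$, define
$$
\Xi_j=\mathcal C_\sigma^{-2}(8|m|)^{1/4}\Big(\frac m2\Big)^{2j}\sum_{\substack{l,n\ge0\\ l+n(n+1)/2=j}}z_l .
$$
Then $|\Xi_j|\le C_j\mu^{2j+1/4}$ on the polydisc $|\gamma_p|\le p$.

Insert Proposition 7.1 into (7.6), and use (7.8), $q\le\delta\mu/2$ and $1/R\le\delta\mu$. This proves (1.1). The identity $\Xi_0=\Xi$ and formula (1.2) follow from (7.7) and (7.1).

It remains to treat $m=0$. The polynomial $\rho^{2j+1/4}\Xi_j$ has degree at most $j$, and depends on $(\rho,m)$ only through $m\rho$. It stays bounded on the polydisc as $m\rho\to0$. By a diagonal argument, all these polynomials converge along a single sequence $m\rho\to0$. Define $\Xi_j$ at $m=0$ by these limits. By (5.5), the bound (1.1) passes to the limit.

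Finally, $-\tau'$ and $\tau''$ are positive and decreasing. By the monotone density theorem, the asymptotic relation in (7.7) may be differentiated twice. So $\Xi$, $\Xi'$ and $\Xi''$ are continuous at $m=0$, and part (c) holds there too. ∎

### Proof of Corollary 2

(a) Take $M=1$ in (1.1). Use $\Xi\le C\mu^{1/4}$ and $1/\Theta(m\delta/2)=1+m\delta+O(m^2\delta^2)$.

(b) The same expansion gives the factor $1+m\delta$. For $m\ne0$, equation (7.5) shows that the coefficient of $\gamma$ in $\Xi_1$ is a negative multiple of $[\![P_3]\!]>0$. For $m=0$, it equals $-\frac3{64}\rho^{-9/4}$. So it never vanishes.

Take the periodic tiling with sides $\delta e^{\pm i\pi/3}$, and let $\delta=\rho/(2n)$. The displacement $\rho e^{i\pi/3}$ has $\gamma=1$, while the displacement $\rho$ has $\gamma=-2$. The two rescaled correlations, at the same distance, therefore differ by a quantity of exact order $\delta^2$.

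(c) Consider the ordered phase at a fixed temperature. By Theorem 3 and Lemma 3.1(b), $\mathbb E[\sigma_u\sigma_{u'}]\to\sqrt k$ as $u'\to\infty$. The plus state has the wired two-point function and is tail trivial. Hence, for every fixed $u$,
$$
\mathbb E^+[\sigma_u]\,\mathbb E^+[\sigma_{u'}]\to\sqrt k\qquad(u'\to\infty).
$$
It follows that $\mathbb E^+[\sigma_u]$ does not depend on $u$, and so equals $k^{1/4}$.

The critical and disordered couplings are at most the ordered couplings of any modulus $k$, by Section 5.3. Letting $k\to0$ shows that their magnetisation vanishes. ∎

## References

[AP1] H. Au-Yang, J. H. H. Perk, *Ising correlations at the critical temperature*, Phys. Lett. A 104 (1984).

[AP2] H. Au-Yang, J. H. H. Perk, *Critical correlations in a Z-invariant inhomogeneous Ising model*, Physica A 144 (1987).

[AP3] H. Au-Yang, J. H. H. Perk, *Susceptibility calculations in periodic and quasiperiodic planar Ising models*, Physica A 321 (2003).

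[B] R. J. Baxter, *Solvable eight-vertex model on an arbitrary planar lattice*, Phil. Trans. R. Soc. A 289 (1978).

[BT] C. Boutillier, B. de Tilière, *The critical Z-invariant Ising model via dimers: locality property*, Comm. Math. Phys. 301 (2011).

[BTR] C. Boutillier, B. de Tilière, K. Raschel, *The Z-invariant Ising model via dimers*, Probab. Theory Related Fields 174 (2019).

[CCK] D. Chelkak, D. Cimasoni, A. Kassel, *Revisiting the combinatorics of the 2D Ising model*, Ann. Inst. Henri Poincaré D 4 (2017).

[CIM] D. Chelkak, K. Izyurov, R. Mahfouf, *Universality of spin correlations in the Ising model on isoradial graphs*, arXiv:2104.12858.

[FPTW] P. J. Forrester, J. H. H. Perk, A. K. Trinh, N. S. Witte, *Leading corrections to the scaling function on the diagonal for the two-dimensional Ising model*, arXiv:1809.09240.

[IL] N. Iorgov, O. Lisovyy, *Ising correlations and elliptic determinants*, arXiv:1012.2856.

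[K] R. Kenyon, *The Laplacian and Dirac operators on critical planar graphs*, Invent. Math. 150 (2002).

[KC] L. P. Kadanoff, H. Ceva, *Determination of an operator algebra for the two-dimensional Ising model*, Phys. Rev. B 3 (1971).

[LM] J.-H. Li, R. Mahfouf, *Conformal invariance in the quantum Ising model*, preprint (2021).

[M1] R. Mahfouf, *Crossing estimates for the Ising model on general s-embeddings*, arXiv:2309.08470.

[M2] R. Mahfouf, *Universality of Ising spin correlations on critical doubly-periodic graphs*, arXiv:2510.25019.

[MW] B. M. McCoy, T. T. Wu, *The Two-Dimensional Ising Model*, Harvard University Press, 1973.

[P] S. C. Park, *On isomonodromic deformation of massive Ising spinors*, arXiv:2211.13468.

[PT] J. Palmer, C. Tracy, *Two-dimensional Ising correlations: convergence of the scaling limit*, Adv. Appl. Math. 2 (1981).

[R] J. R. Reyes Martínez, *Correlation functions for the Z-invariant Ising model*, arXiv:hep-th/9609135.

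[WMTB] T. T. Wu, B. M. McCoy, C. A. Tracy, E. Barouch, *Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region*, Phys. Rev. B 13 (1976).
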